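\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[textwidth=470pt,textheight=650pt,centering]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\dbl}{\Leftrightarrow}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{A local limit theorem for the chemical distance\\ in high-dimensional critical percolation}
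\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider critical bond percolation on $\Z^d$, either nearest-neighbour with $d$ large or sufficiently spread out with $d>6$.
We prove that the probability that the chemical distance from $0$ to $x$ is exactly $n$ equals a multiple of the heat kernel at time $n$, up to an error $o(|x|^{-d})$ which is uniform in $n$.
We also prove that the expected number of vertices at chemical distance exactly $n$ from the origin converges.
The proof combines a lace expansion for the generating function of the distance with the $L^p$ moment approach to deconvolution used by Dickson and Liu.
\end{abstract}

\section{Introduction and results}

In bond percolation on $\Z^d$, the \emph{chemical distance} $\rho(x,y)$ is the number of bonds in a shortest open path from $x$ to $y$.
At the critical point and above six dimensions, a large cluster resembles a critical branching random walk, with $\rho(0,x)$ playing the role of the generation of $x$.
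For the branching random walk, generation $n$ has mean size one, and the mean number of its particles at $x$ obeys the local central limit theorem.
We prove the two corresponding statements for percolation. They concern
\begin{equation}
t_n(x)=\P_{p_c}\bigl(\rho(0,x)=n\bigr).
\end{equation}

Much is known about sums of $t_n(x)$ over long ranges of $n$.
Kozma and Nachmias \cite{KN09} showed that the ball of chemical radius $n$ has expected size of order $n$ (see also \cite{Sap10}), and tail estimates for the chemical distance are proved in \cite{CHS23}.
The closest result to ours is due to Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS25}.
They used the additivity of $\rho$ across pivotal bonds to prove that $\rho(0,x)/|x|^2$, conditioned to be finite, converges in distribution.
More recently, Blanc-Renaudie and Hutchcroft \cite{BH26} obtained the super-Brownian scaling limit of the cluster, and Blanc-Renaudie \cite{B26} obtained local central limit estimates for the two-point function by a renormalisation argument.

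Convergence in distribution determines the sum of $t_n(x)$ over about $|x|^2$ consecutive values of $n$, but it does not determine any single term.
We know of no earlier asymptotic formula for $t_n(x)$, nor of a proof that $\sum_x t_n(x)$ is bounded.
For oriented percolation and lattice trees, the asymptotics of a single generation are known \cite{HS03,Hol08}, and they are among the hypotheses of the general theory of survival probabilities in \cite{HH13}.
The difficulty for percolation is that $\{\rho(0,x)=n\}$ is not an increasing event.
Removing part of the lattice can make it more likely, and the BK inequality does not apply to it.

We derive a lace expansion for $\E z^{\rho(0,x)}$ with $z$ complex, by adapting the expansion of Hara and Slade \cite{HS90}.
(An expansion which records the number of pivotal bonds was proposed in \cite{HHHM}.)
The kernel $\pi_n(x)$ inherits the lack of monotonicity, so the usual bounds for a fixed $n$ are unavailable.
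To get around this we follow Dickson and Liu \cite{DL25}.
Building on \cite{Hara08,LS24,Liu25}, they obtain pointwise asymptotics from \emph{moments} of the kernel.
They measure the $a$-th moment in $L^p$ with $p$ near $d/(d-a+2)$, and they estimate it by dividing the weight between two edge-disjoint paths of a diagram.
Moments in $n$ can be bounded using increasing events.
We show that a moment in $n$ of order slightly more than one, together with spatial $L^p$ moments, gives asymptotics that are pointwise in both $n$ and $x$.
This requires a deconvolution with an imaginary mass; for a real mass, see \cite{LS26}.

\medskip\noindent
{\bf Notation.}
Let $\jb x=1+|x|$, and let $\delta$ be the Kronecker delta at $0$.
The Fourier transform is $\hat f(k)=\sum_x f(x)e^{ik\cdot x}$, for $k\in\T^d=[-\pi,\pi]^d$.
Norms on $\Z^d$ use counting measure, and norms on $\T^d$ use normalised Lebesgue measure.
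Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on the model.
The constants $C,C_0,C_1$ are absolute.

\subsection{The model and main results}

Let $\Omega=\{x\in\Z^d:|x|=1\}$ for the \emph{nearest-neighbour} model, and $\Omega=\{x\in\Z^d:0<\|x\|_\infty\le L\}$ for the \emph{spread-out} model.
The bonds are the pairs $\{x,y\}$ with $y-x\in\Omega$.
Throughout the paper they are open independently with the critical probability $p_c$.
We set $\rho(x,y)=\infty$ if $x$ and $y$ are not connected, and we write
\[
\tau(x)=\P(0\conn x),\qquad P(x)=p_c\1\{x\in\Omega\}.
\]
In the nearest-neighbour model we put $\kappa=2$, and we call $n$ \emph{admissible} for $x$ if $n\equiv\|x\|_1 \pmod 2$.
In the spread-out model we put $\kappa=1$, and every $n$ is admissible.
Thus $t_n(x)=0$ unless $n$ is admissible.

\begin{assumption}\label{ass}
The dimension satisfies $d>6$, and:
\begin{enumerate}[label=(\roman*)]
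\item $\tau(x)\lesssim\jb x^{2-d}$;
\item $0\le\hat\tau(k)\lesssim|k|^{-2}$ for almost every $k$;
\item $(\tau*\tau*\tau)(0)\le1+\beta^3$, $\ |\Omega|\ge\beta^{-3}$, and $1\le p_c|\Omega|\le1+\beta$, for some $0<\beta\le\beta_0$.
\end{enumerate}
Here $\beta_0$ is a small absolute constant, which is fixed during the proof.
\end{assumption}

Assumption~\ref{ass} is known to hold for the nearest-neighbour model with $d$ large, and for the spread-out model with any $d>6$ and $L\ge L_0(d)$.
Part~(i) is proved in \cite{Hara08} and \cite{HHS03}, respectively.
Positivity of $\hat\tau$ is proved in \cite{AN84}, and the upper bound in (ii) is proved in \cite{HS90}.
Both are stated uniformly for $p<p_c$, and they pass to $p_c$ because the two-point function converges in $\ell^2$.
Part~(iii) holds because the triangle diagram and $p_c|\Omega|$ tend to $1$ as $d\to\infty$ or $L\to\infty$ \cite{HS90}; see also \cite{HH17}.
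We also use that $\sum_x\tau(x)=\infty$ \cite{AN84}, and that all clusters are finite when the triangle diagram is finite \cite{BA91}.

For $\sigma>0$, define the heat kernel
\[
h_t(x)=\frac1{(2\pi\sigma^2t)^{d/2}}\exp\Bigl\{-\frac{|x|^2}{2\sigma^2t}\Bigr\}\quad(t>0),
\qquad h_t(x)=0\quad(t\le0).
\]
It is of order $|x|^{-d}$ when $t$ is of order $|x|^2$.
We fix the exponents
\[
\zeta=\frac1{4d},\qquad\alpha=\frac1{4d^2}.
\]

\begin{theorem}\label{thm:main}
Under Assumption~\ref{ass}, there are $A,\sigma\in(0,\infty)$ such that
\begin{equation}
\P\bigl(\rho(0,x)=n\bigr)=\kappa A\,h_n(x)+O\bigl(|x|^{-d-\alpha}\bigr),
\end{equation}
uniformly in $x\ne0$ and in admissible $n$.
Formulas for $A$ and $\sigma$ appear in \eqref{eq:constants}.
\end{theorem}

\begin{corollary}\label{cor}
Under Assumption~\ref{ass}, let $f$ be the probability density
\[
f(t)=\frac{(2\sigma^2)^{1-d/2}}{\Gamma(\frac d2-1)}\,t^{-d/2}e^{-1/(2\sigma^2t)}\qquad(t>0).
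\]
Then, uniformly in admissible $n\ge1$,
\begin{equation}
|x|^2\,\P\bigl(\rho(0,x)=n\bigm|0\conn x\bigr)=\kappa f\bigl(n/|x|^2\bigr)+O\bigl(|x|^{-\alpha/2}\bigr)\qquad(|x|\to\infty).
\end{equation}
\end{corollary}

Our second theorem concerns the sphere $S_n=\{x:\rho(0,x)=n\}$.

\begin{theorem}\label{thm:sphere}
Under Assumption~\ref{ass}, with the same $A$ and $\sigma$,
\begin{equation}\label{eq:sphere}
\sup_{n\ge0}\bigl|\E|S_n|-1\bigr|\le C\beta,\qquad\E|S_n|=A+O(n^{-\zeta}),
\end{equation}
and for every $k\in\R^d$,
\begin{equation}\label{eq:clt}
\lim_{n\to\infty}\E\sum_{x\in S_n}e^{ik\cdot x/\sqrt n}=Ae^{-\sigma^2|k|^2/2}.
\end{equation}
\end{theorem}

\begin{remark}
The exponents $\alpha$ and $\zeta$ have not been optimised, and neither has $\beta_0$.
In particular, our nearest-neighbour result does not reach the threshold $d\ge11$ of \cite{FH17}.
Also, Theorem~\ref{thm:main} is a statement about large $|x|$. It does not identify the decay of $t_n(x)$ in $n$ for a fixed $x$.
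\end{remark}

\subsection{Strategy of proof}

Assumption~\ref{ass} is in force from now on.
For complex $z$ with $|z|\le1$, and with the convention $z^\infty=0$, let
\[
\tau_z(x)=\E z^{\rho(0,x)}=\sum_{n\ge0}t_n(x)z^n .
\]
Then $\tau_1=\tau$ and $|\tau_z|\le\tau$.
The first proposition gives a convolution equation for $\tau_z$ and three moment estimates for its kernel.

\begin{proposition}\label{prop:lace}
There are functions $\pi_n:\Z^d\to\R$ $(n\ge0)$, invariant under the lattice symmetries and vanishing at $x$ unless $n$ is admissible for $x$, such that $\Pi_z=\sum_n\pi_nz^n$ and $J_z=zP*(\delta+\Pi_z)$ satisfy
\begin{equation}\label{eq:OZ}
\tau_z=\delta+\Pi_z+J_z*\tau_z\qquad(|z|\le1).
\end{equation}
Moreover,
\begin{gather}
\sum_{n,x}(1+n)|\pi_n(x)|\le C_0\beta,\label{eq:mom1}\\
\sum_{n,x}n^{1+\zeta}|\pi_n(x)|<\infty,\label{eq:mom2}\\
\Bigl\|\jb x^{2(d-2)}\sum_n|\pi_n(x)|\Bigr\|_\infty<\infty.\label{eq:mom3}
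\end{gather}
\end{proposition}

Write $J_z=\sum_nj_nz^n$.
Since $2(d-2)\ge d+3$ for $d\ge7$, the estimate \eqref{eq:mom3} gives
\begin{equation}\label{eq:decay}
\sum_n\bigl(|\pi_n(x)|+|j_n(x)|\bigr)\lesssim\jb x^{-d-3}.
\end{equation}
We define
\begin{equation}\label{eq:constants}
M=\sum_{n,x}nj_n(x),\qquad
A=\frac{1+\hat\Pi_1(0)}M,\qquad
\sigma^2=\frac1{dM}\sum_x|x|^2J_1(x).
\end{equation}
By \eqref{eq:mom1}, both $M$ and $A$ are within $C\beta$ of $1$.
Let $I=[-\pi/\kappa,\pi/\kappa]$, and for $(\theta,k)\in I\times\T^d$ let
\[
\lambda=\bigl(|\theta|+|k|^2\bigr)^{1/2}.
\]

\begin{lemma}\label{lem:IR}
We have $\hat J_1(0)=1$ and $\sigma^2>0$.
For $z=e^{i\theta}$, uniformly in $(\theta,k)\in I\times\T^d$,
\begin{gather}
|1-\hat J_z(k)|\gtrsim\lambda^2,\label{eq:IR}\\
1-\hat J_z(k)=M\bigl(\tfrac12\sigma^2|k|^2-i\theta\bigr)+O(\lambda^{2+2\zeta}),
\qquad1+\hat\Pi_z(k)=MA+O(\lambda^2).\label{eq:taylor}
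\end{gather}
\end{lemma}

The lemma shows that $\hat\tau_z(k)$ is close, for small $\lambda$, to the space-time Fourier transform of $Ah$.
The next proposition turns this into a pointwise statement.

\begin{proposition}\label{prop:decon}
As $|x|\to\infty$,
\[
\sup_{t\in\R}\,\biggl|\frac1{2\pi}\int_Ie^{-i\theta t}\,\tau_{e^{i\theta}}(x)\dd\theta-Ah_t(x)\biggr|\lesssim|x|^{-d-\alpha}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to consider large $|x|$.
Since $\sum_nt_n(x)\le1$,
\[
t_n(x)=\frac1{2\pi}\int_{-\pi}^\pi e^{-i\theta n}\tau_{e^{i\theta}}(x)\dd\theta .
\]
If $n$ is admissible, the integrand has period $2\pi/\kappa$.
The integral is then $\kappa$ times the integral over $I$, and Proposition~\ref{prop:decon} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $y$ lies on a shortest open path from $0$ to $x$, then $\{0\conn y\}$ and $\{y\conn x\}$ occur disjointly.
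By the BK inequality \cite{Grim99} and Assumption~\ref{ass}(i),
\[
\sum_nnt_n(x)\le(\tau*\tau)(x)\lesssim|x|^{4-d}.
\]
The sum of $t_n(x)$ over $n>|x|^{2+\alpha/2}$ is therefore $O(|x|^{2-d-\alpha/2})$.
The same is true for $h_n(x)$, since $h_n(x)\lesssim n^{-d/2}$.
For smaller $n$ we use Theorem~\ref{thm:main}.
The function $t\mapsto h_t(x)$ is unimodal with maximum $O(|x|^{-d})$, so we may replace the resulting sum by an integral:
\[
\tau(x)=A\int_0^\infty h_t(x)\dd t+O\bigl(|x|^{2-d-\alpha/2}\bigr).
\]
The integral is a positive multiple of $|x|^{2-d}$, and $|x|^2h_n(x)/\int_0^\infty h_t(x)\dd t=f(n/|x|^2)$.
We conclude by dividing the formula of Theorem~\ref{thm:main} by $\tau(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
For a power series $u=\sum_mu[m]z^m$, let $\|u\|=\sum_m|u[m]|$ and $\|u\|_*=\sum_mm^\zeta|u[m]|$.
The first norm is submultiplicative, and $\|uv\|_*\le\|u\|_*\|v\|+\|u\|\|v\|_*$.
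Define
\[
u_k(z)=\sum_{m\ge0}z^m\sum_{n>m}\hat\jmath_n(k),
\qquad\text{so that}\qquad
\hat J_1(k)-\hat J_z(k)=(1-z)u_k(z).
\]
We have $u_0(1)=M$.
By \eqref{eq:mom1} and \eqref{eq:mom2}, $\|u_0-1\|\le C\beta$ and $\|u_0\|_*<\infty$.
By dominated convergence, $\|u_k-u_0\|\to0$ as $k\to0$.
The Neumann series for $1/u_0$ shows that $w_0(z)=(1+\hat\Pi_z(0))/u_0(z)$ satisfies
\[
\|w_0-1\|\le C\beta,\qquad\|w_0\|_*<\infty,\qquad w_0(1)=A.
\]

For $|z|<1$, the function $\tau_z$ is summable, because $|S_n|\lesssim(1+n)^d$.
By \eqref{eq:OZ} and $\hat J_1(0)=1$,
\[
\sum_n\E|S_n|\,z^n=\hat\tau_z(0)=\frac{w_0(z)}{1-z}.
\]
Hence $\E|S_n|=\sum_{m\le n}w_0[m]$, which proves \eqref{eq:sphere}.

For small $k\ne0$, define $r=r(k)\in(0,1)$ by $M(1-r)=1-\hat J_1(k)$. Then
\[
\frac{1-\hat J_z(k)}{1-rz}
=u_0(z)+\frac{1-z}{1-rz}\bigl(u_k(z)-u_0(z)\bigr)
+\sum_{m\ge0}u_0[m]\,\frac{(1-r)(1-z^{m+1})}{1-rz}.
\]
We have $\|(1-z)/(1-rz)\|=2$, and the last fraction has norm at most $2\min\{1,(1-r)(m+1)\}$.
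The right-hand side therefore tends to $u_0$ in norm as $k\to0$.
It follows that $\hat\tau_z(k)=w_k(z)/(1-rz)$ with $\|w_k-w_0\|\to0$, that is,
\[
\hat t_n(k)=\sum_{m\le n}w_k[m]\,r(k)^{n-m}.
\]
By \eqref{eq:taylor}, $r(k/\sqrt n)^{n-m}\to e^{-\sigma^2|k|^2/2}$ for each fixed $k$ and $m$.
Dominated convergence gives \eqref{eq:clt}.
\end{proof}

\subsection{Organisation}

Proposition~\ref{prop:lace}, Lemma~\ref{lem:IR} and Proposition~\ref{prop:decon} remain to be proved.
Section~\ref{sec:lace} derives the expansion, bounds its diagrams, and proves Proposition~\ref{prop:lace}.
Section~\ref{sec:IR} contains the proof of Lemma~\ref{lem:IR}.
In Section~\ref{sec:decon} we carry out the deconvolution.

\section{Expansion and diagrammatic estimates}\label{sec:lace}

\subsection{The expansion}

In this section, all open paths are self-avoiding and may have length zero.
We write $x\dbl y$ if $x=y$ or if two bond-disjoint open paths join $x$ to $y$.
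For $B\subset\Z^d$, let $\rho^B(y,x)$ be the length of a shortest open path from $y$ to $x$ that has no vertex in $B$.
It is infinite if there is no such path, in particular if $x$ or $y$ belongs to $B$.
Let $\tau_z^B(y,x)=\E z^{\rho^B(y,x)}$.

Suppose that $y\conn x$.
A directed bond is \emph{pivotal} for $(y,x)$ if every open path from $y$ to $x$ traverses it.
List the pivotal bonds in order as $(v_0,u_1),\dots,(v_{m-1},u_m)$, and put $u_0=y$ and $v_m=x$.
By Menger's theorem, $u_i\dbl v_i$.
An open path from $u_i$ to $v_i$ cannot use a bridge of the cluster, so each of its vertices $a$ satisfies $a\dbl v_i$.
The open paths from $y$ to $x$ are exactly the concatenations of such paths with the pivotal bonds.
Therefore, for every $B$ including $B=\varnothing$,
\begin{equation}\label{eq:add}
\rho^B(y,x)=m+\sum_{i=0}^m\rho^B(u_i,v_i).
\end{equation}
We define
\begin{align*}
W_0(y,x)&=\1\{y\dbl x\}\,z^{\rho(y,x)},\\
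W(y,x;B)&=z^m\prod_{i<m}z^{\rho^B(u_i,v_i)}\,\Bigl(z^{\rho(u_m,x)}-z^{\rho^B(u_m,x)}\Bigr),
\end{align*}
and we set both equal to zero when $y$ and $x$ are not connected.
Cutting at the first pivotal bond gives
\begin{equation}\label{eq:path0}
z^{\rho(y,x)}=W_0(y,x)+z\sum_{(v,v')\text{ pivotal for }(y,x)}W_0(y,v)\,z^{\rho(v',x)}.
\end{equation}
By \eqref{eq:add} and the identity $\prod_ic_i-\prod_ic_i'=\sum_j\bigl(\prod_{i<j}c_i'\bigr)(c_j-c_j')\prod_{i>j}c_i$, we also have
\begin{equation}\label{eq:path1}
z^{\rho(y,x)}-z^{\rho^B(y,x)}=W(y,x;B)+z\sum_{(v,v')\text{ pivotal for }(y,x)}W(y,v;B)\,z^{\rho(v',x)}.
\end{equation}

For a directed bond $b$, let $\mathcal C^b(y)$ be the vertex set of the cluster of $y$ after $b$ has been closed.
The next lemma is the factorisation of \cite{HS90}, with weights.

\begin{lemma}\label{lem:factor}
Let $b=(v,v')$, and let $Y$ be either $W_0(y,v)$ or $W(y,v;B)$ with $B$ deterministic. Then
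\[
\E\bigl[Y\,\1\{b\text{ is pivotal for }(y,x)\}\,z^{\rho(v',x)}\bigr]
=p_c\,\E\bigl[Y\,\tau_z^{\mathcal C^b(y)}(v',x)\bigr].
\]
\end{lemma}

\begin{proof}
We compare the contributions of the event $\{\mathcal C^b(y)=D\}$ to the two sides, for each finite set $D$.
If $v'\in D$, then $b$ is not pivotal and $\tau^D_z(v',x)=0$.
If neither $v$ nor $v'$ is in $D$, then $Y=0$.

Let $v\in D$ and $v'\notin D$.
The variable $Y$ is a function of the set of open paths from $y$ to $v$, and these paths stay in $D$.
So $Y\1\{\mathcal C^b(y)=D\}$ is determined by the bonds other than $b$ that meet $D$.
On this event, $b$ is pivotal if and only if $b$ is open and $\rho^D(v',x)<\infty$, and in that case $\rho(v',x)=\rho^D(v',x)$.
Since $\rho^D$ depends only on bonds that do not meet $D$, the claim follows by independence.
\end{proof}

Let $\omega_0,\omega_1,\dots$ be independent configurations.
Fix $N\ge0$ and directed bonds $b_i=(v_i,y_{i+1})$ for $0\le i<N$.
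Put $y_0=0$ and $v_N=x$, and let $B_i$ be the set $\mathcal C^{b_i}(y_i)$ in $\omega_i$.
Define
\begin{equation}\label{eq:PiN}
\Pi^{(N)}_z(x)=(zp_c)^N\sum_{b_0,\dots,b_{N-1}}\E\Bigl[W_0(0,v_0)\prod_{i=1}^NW(y_i,v_i;B_{i-1})\Bigr],
\end{equation}
where the factor with endpoint $v_i$ is evaluated in $\omega_i$.
Let $\bar\Pi^{(N)}_z(x)$ be the same expression with every factor replaced by its absolute value.
In Section~\ref{sec:pf-lace} we show that $\sum_N\|\bar\Pi_z^{(N)}\|_1<\infty$, which justifies the rearrangements below.

We take expectations in \eqref{eq:path0} and apply Lemma~\ref{lem:factor}.
We then write
\[
\tau_z^B(y,x)=\tau_z(x-y)-\bigl(\tau_z(x-y)-\tau_z^B(y,x)\bigr),
\]
expand the bracket using \eqref{eq:path1} and Lemma~\ref{lem:factor} in a new configuration, and repeat.
By induction on $N$,
\begin{equation}\label{eq:finite}
\tau_z=\sum_{i=0}^N(-1)^i\bigl(\Pi_z^{(i)}+zP*\Pi_z^{(i)}*\tau_z\bigr)+\mathcal R_N,
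\end{equation}
where
\[
\mathcal R_N(x)=(-zp_c)^{N+1}\sum_{b_0,\dots,b_N}\E\Bigl[W_0(0,v_0)\prod_{i=1}^NW(y_i,v_i;B_{i-1})\,
\bigl(\tau_z(x-y_{N+1})-\tau_z^{B_N}(y_{N+1},x)\bigr)\Bigr]
\]
and $b_N=(v_N,y_{N+1})$ is now summed as well.
In particular, $|\mathcal R_N(x)|\le2p_c|\Omega|\,\|\bar\Pi_z^{(N)}\|_1$.

\subsection{Diagrams}

If $W(y,v;B)\ne0$, then $y\conn v$ and the shortest paths in the last piece $(u_m,v)$ meet $B$.
Hence $a\dbl v$ for some $a\in B$.
The integrand of \eqref{eq:PiN} therefore vanishes outside the following event $\mathcal E$: there are vertices $a_0=0,a_1,\dots,a_N$ such that
\begin{equation}\label{eq:event}
y_i\conn v_i,\qquad a_i\dbl v_i,\qquad y_i\conn a_{i+1}\qquad\text{in }\omega_i\quad(0\le i\le N),
\end{equation}
with the last condition omitted when $i=N$.

Let $Q_i$ be the set of vertices that lie on an open path from $y_i$ to $v_i$ in $\omega_i$.
The integrand of \eqref{eq:PiN}, multiplied by $z^N$, is a signed sum of at most $2^N$ monomials $z^n$.
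Each exponent has the form $n=N+n_0+\dots+n_N$, where $n_i$ is the length of an open path from $y_i$ to $v_i$ in $\omega_i$.
Thus $n$ is admissible for $x$, and $1+n\le\sum_i|Q_i|$.
If $\pi_n^{(N)}$ denotes the coefficient of $z^n$ in $\Pi_z^{(N)}$, then for $s\ge0$,
\begin{equation}\label{eq:coef}
\sum_n(1+n)^s|\pi^{(N)}_n(x)|\le(2p_c)^N\sum_{b_0,\dots,b_{N-1}}\E\Bigl[\1_{\mathcal E}\Bigl(\sum_{i=0}^N|Q_i|\Bigr)^s\Bigr].
\end{equation}
The right-hand side also bounds $\bar\Pi_z^{(N)}(x)$.
It involves only increasing functions of the configurations, so we can estimate it with the BK inequality.
The following graphs describe the disjoint connections that occur.

\begin{definition}\label{def:diagram}
A \emph{diagram of order $N$} is a multigraph made from blocks $0,\dots,N$. Block $i$ is constructed in four steps.
\begin{enumerate}[label=(\arabic*)]
\item Join two vertices $a_i,v_i$ by two parallel edges. This cycle, however it is later subdivided, is the \emph{core}.
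\item If $i>0$, subdivide an edge and join the new vertex to a new leaf $y_i$. The new edge, however it is later subdivided, is the \emph{stem}.
\item If the block is \emph{marked}, add a vertex $q$ in one of two ways. Either subdivide an edge by $q$, or subdivide the core twice and join the two new vertices by a path of two edges with middle vertex $q$. Such a path is an \emph{ear}.
\item If $i<N$, subdivide any edge and join the new vertex to a new leaf $w_i$. The new edge is the \emph{branch}.
\end{enumerate}
At most one block is marked.
For $1\le i\le N$, we identify $y_i$ with $v_{i-1}$ and $w_{i-1}$ with $a_i$.
The \emph{terminals} are $a_0$, $v_N$, and $q$ if it is present.
The $N$ edges that ended at the leaves $y_i$ carry the function $f_e=P*\tau$, and all other edges carry $f_e=\tau$.
\end{definition}

A diagram of order $N$ has at most $10(N+1)$ edges, and there are at most $C^{N+1}$ such diagrams.
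A \emph{placement} is a map from the vertices to $\Z^d$, not necessarily injective, that sends $a_0$ to $0$.
Its \emph{weight} is $\prod_ef_e(x_e)$, where $x_e$ is the displacement along the edge $e$.

\begin{lemma}\label{lem:BK}
The sum $p_c^N\sum_{b_0,\dots,b_{N-1}}\P(\mathcal E)$ is at most the total weight of the placements of unmarked diagrams of order $N$ that send $v_N$ to $x$.
For $u\in\Z^d$, the same holds for $\mathcal E\cap\{u\in Q_j\}$, using diagrams in which block $j$ is marked and placements that also send $q$ to $u$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:event} holds.
We realise the edges of a block by bond-disjoint open paths in $\omega_i$.
For the core, take two bond-disjoint paths from $a_i$ to $v_i$.
Next choose an open path $\gamma$ from $y_i$ to $v_i$, passing through $u$ if the block is marked.
For the stem, take $\gamma$ up to its first visit to the core.
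When $i=0$ this part is trivial, since $y_0=a_0$.

If the block is marked and $u$ lies on the stem or the core, we subdivide there.
Otherwise $u$ is an interior vertex of an excursion of $\gamma$ away from the core.
This excursion shares no bond with the core or the stem, and we take it as the ear.
For the branch, follow an open path from $a_{i+1}$ to $y_i$ until it first meets the paths already chosen.

We apply a union bound over the blocks and their placements, and then the BK inequality in each of the independent configurations.
For $i\ge1$, the sum over $y_i$ with the factor $P(y_i-v_{i-1})$ changes the function on the edge at $y_i$ from $\tau$ to $P*\tau$.
\end{proof}

Some of these diagrams do not occur in the usual expansion, because of the ears and because the branch may leave from any side of the core.
We treat them all at once, using only their connectivity.
For a set $S$ of vertices, let $\partial S$ be the set of edges with exactly one endpoint in $S$.

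\begin{lemma}\label{lem:cuts}
Every diagram is $2$-edge-connected.
If a nonempty set $S$ contains no terminal, then $|\partial S|\ge3$.
\end{lemma}

\begin{proof}
Let $V_i$ consist of the vertices of block $i$ other than $y_i$ and $w_i$.
These sets partition the vertex set, and each induces a connected graph.
Exactly two edges join $V_{i-1}$ to $V_i$, and there are no other edges between different sets $V_i$.

Every edge of a core or an ear lies on a cycle.
The stem of block $i$ and the branch of block $i-1$ lie on a common cycle, which is completed through the core of block $i$ and through $V_{i-1}$.
So there is no bridge.
In particular, there are two edge-disjoint paths $\gamma_1,\gamma_2$ from $a_0$ to $v_N$.
For every $i\ge1$, each of them uses exactly one of the two edges between $V_{i-1}$ and $V_i$.

Now let $S$ be nonempty and free of terminals, and suppose first that $S\subset V_i$.
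All vertices of $S$ have degree three, so $|\partial S|=3|S|-2e(S)$, where $e(S)$ is the number of edges inside $S$.
If $S$ spans no cycle, then $|\partial S|\ge|S|+2\ge3$.
Since $q\notin S$, the only cycle that $S$ can span is the core.
In that case $0<i<N$, the core has at least three vertices, and $e(S)\le|S|$.
Thus $|\partial S|\ge|S|\ge3$.

By Menger's theorem, every non-terminal $u\in V_i$ is therefore the start of three edge-disjoint paths, each stopped when it first reaches a terminal or leaves $V_i$.
A path that leaves $V_i$ does so along an edge of $\gamma_1$ or $\gamma_2$.
We continue it along that path, backwards to $a_0$ or forwards to $v_N$.
These continuations are mutually edge-disjoint and use no edge that meets $V_i$.
So every non-terminal vertex is joined to the set of terminals by three edge-disjoint paths, which proves the claim for general $S$.
\end{proof}

\subsection{Bound on diagrams}

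The next lemma is a H\"older inequality of the kind used in power counting (see \cite{AB89}).
The three spanning trees in its proof are found as in Jaeger's proof of the $8$-flow theorem \cite{Jae79}.

\begin{lemma}\label{lem:holder}
Consider a finite multigraph with a root and with oriented edges, loops being allowed.
Suppose that every partition of its vertex set into nonempty sets $S_1,\dots,S_c$ satisfies
\begin{equation}\label{eq:partition}
\sum_{l=1}^c|\partial S_l|\ge3(c-1).
\end{equation}
Then, for nonnegative functions $f_e\in\ell^{3/2}(\Z^d)$,
\[
\sum_{\textup{placements}}\ \prod_ef_e(x_e)\le\prod_e\|\hat f_e\|_3,
\]
where the root is placed at $0$.
\end{lemma}

\begin{proof}
By the theorem of Tutte and Nash-Williams \cite{Tut61,NW61}, a multigraph has three edge-disjoint spanning trees if every partition into $c$ sets is crossed by at least $3(c-1)$ edges.
By \eqref{eq:partition}, this applies once each edge is doubled.
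Hence the original graph has spanning trees $T_1,T_2,T_3$ with no edge common to all three.
Partition the edges into sets $E_1,E_2,E_3$ with $E_l\cap T_l=\varnothing$.

Since $\|\hat f\|_3\le\|f\|_{3/2}$, we may assume by approximation that each $f_e$ has finite support.
The displacement vectors $(x_e)$ of the placements form a group.
Its annihilator is the compact group $\mathcal K$ of families $(k_e)$, with $k_e\in(\R/2\pi\Z)^d$, that have zero divergence at every vertex.
By Poisson summation, the sum in the statement equals $\int_{\mathcal K}\prod_e\hat f_e(k_e)$, where the integral is with respect to the Haar probability measure.

The values $k_e$ off a spanning tree can be chosen freely, and they determine the values on the tree.
Thus, for each $l$, the variables $(k_e)_{e\in E_l}$ are independent and uniform.
H\"older's inequality gives
\[
\int_{\mathcal K}\prod_e|\hat f_e(k_e)|
\le\prod_{l=1}^3\biggl(\int_{\mathcal K}\prod_{e\in E_l}|\hat f_e(k_e)|^3\biggr)^{1/3}
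=\prod_e\|\hat f_e\|_3.\qedhere
\]
\end{proof}

We will use three bounds on the edge functions.
Since $\frac32(d-\frac94)>d$ for $d\ge7$, Assumption~\ref{ass}(i) gives
\begin{equation}\label{eq:weighted}
\jb x^{1/4}\tau(x)\in\ell^{3/2},\qquad\jb x^{1/4}(P*\tau)(x)\in\ell^{3/2}.
\end{equation}
For $t\ge0$ we have $|t-1|^3\le t^3-3t+2$.
The mean of $\hat\tau$ is $1$ and the mean of $\hat\tau^3$ is $(\tau*\tau*\tau)(0)$, so $\|\hat\tau-1\|_3\le\beta$.
Also $\|\hat P\|_3^3\le\|\hat P\|_\infty\|P\|_2^2=(p_c|\Omega|)^3/|\Omega|$.
Consequently
\begin{equation}\label{eq:lines}
\|\hat\tau\|_3\le2,\qquad\|\hat P\hat\tau\|_3\le4\beta.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:lace}}\label{sec:pf-lace}

\emph{The first moment in $n$.}
Every diagram satisfies \eqref{eq:partition}.
Indeed, if $c\ge2$, Lemma~\ref{lem:cuts} gives $|\partial S_l|\ge2$ for every part, and $|\partial S_l|\ge3$ for all parts except the at most three that contain a terminal.
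We use \eqref{eq:coef} with $s=1$, write $|Q_j|=\sum_u\1\{u\in Q_j\}$, and apply Lemmas~\ref{lem:BK} and~\ref{lem:holder}.
By \eqref{eq:lines},
\begin{equation}\label{eq:first}
\sum_{n,x}(1+n)|\pi_n^{(N)}(x)|\le C_1^{N+1}\beta^N ,
\end{equation}
and $\|\bar\Pi_z^{(N)}\|_1$ obeys the same bound.
We require $\beta_0\le1/(2C_1)$.
Then $\mathcal R_N\to0$ in \eqref{eq:finite}, and \eqref{eq:OZ} holds with
\[
\delta+\Pi_z=\sum_{N\ge0}(-1)^N\Pi_z^{(N)}.
\]
Symmetry is clear from the construction, and admissibility was noted before \eqref{eq:coef}.

The terms with $N\ge1$ contribute at most $C\beta$ to \eqref{eq:mom1}.
For $N=0$ we have $\Pi_z^{(0)}(0)=1$, which accounts for $\delta$.
If $x\ne0$, then some edge of the placement has $x_e\ne0$, and on that edge we may use $\tau(x_e)\le(P*\tau)(x_e)$.
Lemma~\ref{lem:holder} then bounds the contribution of $N=0$ and $x\ne0$ by $C\beta$.
This proves \eqref{eq:mom1}.

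\smallskip\noindent
\emph{The moment of order $1+\zeta$ in $n$.}
At least half of the points $u$ of a finite set $Q\subset\Z^d$ satisfy $\jb u\gtrsim|Q|^{1/d}$.
Since $\zeta=1/(4d)$, it follows that
\[
\Bigl(\sum_{j=0}^N|Q_j|\Bigr)^{1+\zeta}\le(N+1)\sum_{j=0}^N|Q_j|^{1+\zeta}\lesssim(N+1)\sum_{j=0}^N\sum_{u\in Q_j}\jb u^{1/4}.
\]
In a placement that sends $q$ to $u$, we have $\jb u^{1/4}\le\sum_e\jb{x_e}^{1/4}$.
We therefore obtain the same diagrams as before, with one edge function multiplied by $\jb\cdot^{1/4}$.
By \eqref{eq:weighted}, the Fourier transform of the new function is in $L^3$.
At most one factor $\beta$ is lost, so
\[
\sum_{n,x}n^{1+\zeta}|\pi_n^{(N)}(x)|\lesssim(N+1)^2C_1^{N}\beta^{N-1}.
\]
Summation over $N$ proves \eqref{eq:mom2}.

\smallskip\noindent
\emph{The spatial moment.}
We use \eqref{eq:coef} with $s=0$.
Fix an unmarked diagram of order $N$, and two edge-disjoint paths $\gamma_1,\gamma_2$ in it from $a_0$ to $v_N$.
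As in \cite{Hara08,DL25}, we put half of the weight $\jb x^{2(d-2)}$ on each path.
If a placement sends $v_N$ to $x$, then each $\gamma_l$ has an edge $e_l$ with $|x_{e_l}|\ge|x|/(10(N+1))$.
By Assumption~\ref{ass}(i),
\[
f_{e_1}(x_{e_1})f_{e_2}(x_{e_2})\lesssim(N+1)^{2(d-2)}\jb x^{-2(d-2)}.
\]
We extract this factor, delete $e_1$ and $e_2$, and merge $a_0$ and $v_N$ into a single root.
The functions on edges that met $v_N$ are translated by $\pm x$, which does not change $\|\hat f_e\|_3$.

We check \eqref{eq:partition} for the new graph.
Let $c\ge2$, and let $S_1$ be the part that contains the root.
Before the deletion, every part has at least three boundary edges, by Lemma~\ref{lem:cuts} applied to $S_2,\dots,S_c$ and to their union.
If at most one of $e_1,e_2$ joins different parts, the sum in \eqref{eq:partition} is at least $3c-2$ after the deletion.
If both do, then $\gamma_1$ and $\gamma_2$ both leave $S_1$ and return to it, so $|\partial S_1|\ge4$ before the deletion.
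Afterwards the sum is at least $3c+1-4=3(c-1)$.

Thus Lemma~\ref{lem:holder} applies.
At most two factors $\beta$ are lost, and there are $O((N+1)^2)$ choices of $(e_1,e_2)$, so
\[
\sum_n|\pi_n^{(N)}(x)|\lesssim(N+1)^{2d-2}\,C_1^{N}\beta^{N-2}\,\jb x^{-2(d-2)}.
\]
Summation over $N$ proves \eqref{eq:mom3}. \qed

\section{Proof of Lemma~\ref{lem:IR}}\label{sec:IR}

Since $\tau\in\ell^2$, equation \eqref{eq:OZ} at $z=1$ gives
\[
(1-\hat J_1)\,\hat\tau=1+\hat\Pi_1\in[\tfrac12,\tfrac32]
\]
almost everywhere, provided $\beta_0$ is small.
By Assumption~\ref{ass}(ii) and the continuity of $\hat J_1$,
\begin{equation}\label{eq:IR1}
1-\hat J_1(k)\gtrsim|k|^2\qquad(k\in\T^d).
\end{equation}
If $\hat J_1(0)<1$, then $\hat\tau$ is bounded, and so are its Fej\'er means at $k=0$.
As $\tau\ge0$, this contradicts $\sum_x\tau(x)=\infty$.
Hence $\hat J_1(0)=1$.

For all real $u,v$,
\[
1-e^{iu}\cos v=-iu+\tfrac12v^2+O\bigl(|u|^{1+\zeta}+|v|^{2+2\zeta}\bigr).
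\]
We take $u=n\theta$ and $v=k\cdot x$, multiply by $j_n(x)$, and sum over $n$ and $x$.
The error terms are summable by \eqref{eq:mom2} and \eqref{eq:decay}.
By lattice symmetry, we get the first formula in \eqref{eq:taylor}.
The second formula follows in the same way from $|1-e^{iu}\cos v|\le|u|+v^2$.
Comparison with \eqref{eq:IR1} shows that $\sigma^2>0$.

It remains to prove \eqref{eq:IR}.
Let $|z|=1$, and suppose first that $\hat P(k)\ge0$.
Then $a=\hat J_1(k)$ lies in $[0,1]$, and $\hat P(k)\le2a$.
Since $\operatorname{Re}(1-z)\ge0$,
\[
|1-za|=|(1-a)+a(1-z)|\ge\max\{1-a,\ a|1-z|\}.
\]
By \eqref{eq:mom1}, if $\beta_0$ is small,
\[
|\hat J_z(k)-za|=\hat P(k)\,|\hat\Pi_z(k)-\hat\Pi_1(k)|\le2C_0\beta\,a|1-z|\le\tfrac12a|1-z|.
\]
Using \eqref{eq:IR1} and $|1-z|\le a|1-z|+2(1-a)$, we conclude that
\begin{equation}\label{eq:IRpos}
|1-\hat J_z(k)|\gtrsim|1-z|+|k|^2\qquad\text{if }\hat P(k)\ge0.
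\end{equation}

Now suppose that $\hat P(k)<0$. We show that $|1-\hat J_z(k)|\gtrsim1$ for $\theta\in I$.
In the nearest-neighbour model, admissibility implies that $\hat J_z(k)=\hat J_{-z}(k')$, where $k'=k+(\pi,\dots,\pi)$ modulo $2\pi$.
Since $\hat P(k')>0$, and $|1+z|\ge1$ for $\theta\in I$, the claim follows from \eqref{eq:IRpos}.

In the spread-out model,
\[
\hat P(k)=p_c\Bigl(\prod_{l=1}^dD_L(k_l)-1\Bigr),\qquad D_L(t)=\frac{\sin((L+\frac12)t)}{\sin(t/2)}.
\]
If $D_L(t)<0$, then $|t|\ge2\pi/(2L+1)$, so $|D_L(t)|\le\frac12(2L+1)$.
Hence $\hat P\ge-\frac12p_c(|\Omega|+3)\ge-\frac23$ if $\beta_0$ is small.
Therefore $|\hat J_z(k)|\le\frac23(1+C_0\beta)\le\frac34$ whenever $\hat P(k)<0$. \qed

\section{Proof of Proposition~\ref{prop:decon}}\label{sec:decon}

We truncate $J_z$ at a distance slightly smaller than $|x|$.
The truncated problem is then solved by integration by parts.
To control the effect of the truncation, we need a sharp $\ell^1$ bound on the convolution inverse, and this is where the $L^p$ moments are used.

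\subsection{Fourier transform estimates}

The following lemma is a version, with a mass $\mu$, of the derivative estimates in \cite[Section~3]{DL25} and \cite{LS24}.

\begin{lemma}\label{lem:L1}
Let $0<\mu\le2$.
Let $F:\Z^d\to\mathbb C$ be even and finitely supported, and suppose that
\[
|F(y)|\le K\jb y^{-d-3},\qquad|\hat F(k)|\ge K^{-1}(\mu+|k|)^2 .
\]
Then the function $G$ with $\hat G=1/\hat F$ satisfies $\|G\|_1\lesssim\mu^{-2}$, with a constant that depends only on $d$ and $K$.
\end{lemma}

\begin{proof}
Let $\partial$ be the derivative in one of the coordinates of $k$.
For an integer $a$ with $2\le a\le\frac d2+2$, the exponent $p_a=d/(d-a+2)$ lies in $[1,2]$, and $\bigl\||y|^aF(y)\bigr\|_{p_a}\lesssim1$.
By the Hausdorff--Young inequality,
\begin{equation}\label{eq:HY}
\|\partial^a\hat F\|_{d/(a-2)}\lesssim1 .
\end{equation}
Since $F$ is even, the case $a=2$ also gives $|\partial\hat F(k)|\lesssim|k|$.

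Let $m$ be an integer with $|m-\frac d2|\le1$.
The derivative $\partial^m\hat G$ is a linear combination of terms
\[
\frac1{\hat F}\prod_l\frac{\partial^{a_l}\hat F}{\hat F},\qquad a_l\ge1,\quad\sum_la_l=m.
\]
Put $b=\sum_{l:\,a_l\ge2}(a_l-2)$, so that $0\le b<\frac d2$.
The term is bounded by a multiple of
\[
(\mu+|k|)^{b-m-2}\prod_{l:\,a_l\ge2}|\partial^{a_l}\hat F(k)|.
\]
By \eqref{eq:HY}, the product is bounded in $L^{d/b}$.
Define $r$ by $d/r=\frac d2-b$.
Since $m+2>\frac d2$, the $L^r$ norm of the first factor is $O(\mu^{d/2-m-2})$.
H\"older's inequality and Parseval's identity now give
\[
\bigl\||y|^mG(y)\bigr\|_2\lesssim\mu^{d/2-m-2}.
\]

We apply the Cauchy--Schwarz inequality with $m=\lceil\frac d2\rceil-1$ on $\{0<|y|\le1/\mu\}$, and with $m=\lfloor\frac d2\rfloor+1$ on $\{|y|>1/\mu\}$.
In each case the $\ell^2$ norm of $|y|^{-m}$ over the region is $O(\mu^{m-d/2})$, so the region contributes $O(\mu^{-2})$ to $\|G\|_1$.
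Finally, $|G(0)|\le\|\hat G\|_\infty\lesssim\mu^{-2}$.
\end{proof}

\subsection{Deconvolution}

\begin{proof}[Proof of Proposition~\ref{prop:decon}]
Let $X=|x|$ be large, and set
\[
R=X^{1-\alpha},\qquad\theta_0=X^{-2-d\alpha},\qquad I'=\{\theta\in I:|\theta|\ge\theta_0\}.
\]
We write $z=e^{i\theta}$ and $g=\delta+\Pi_z$.
For a function $f$ on $\Z^d$, let $f^<(y)=f(y)\1\{|y|\le R\}$ and $f^>=f-f^<$.
A quantity is called \emph{negligible} if it is $O(X^{-d-\alpha})$ uniformly in $t$.

\smallskip\noindent
\emph{Step 1: Truncation.}
Since $|\tau_z(x)|\le\tau(x)\lesssim X^{2-d}$, the integral over $|\theta|<\theta_0$ is negligible.

Let $\theta\in I'$.
By \eqref{eq:decay},
\[
\|g^>\|_1+\|J_z^>\|_1\lesssim R^{-3},\qquad\|g^>\|_\infty+\|J_z^>\|_\infty\lesssim R^{-d-3}.
\]
Since $R^{-3}/\theta_0=X^{-1+(d+3)\alpha}\to0$, it follows from \eqref{eq:IR} that $F=\delta-J_z^<$ satisfies $|\hat F(k)|\gtrsim\lambda^2$.
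By Lemma~\ref{lem:L1} with $\mu=|\theta|^{1/2}$, its inverse satisfies $\|G\|_1\lesssim|\theta|^{-1}$.

Equation \eqref{eq:OZ} reads $F*\tau_z=g+J_z^>*\tau_z$. Hence
\[
\tau_z=G*g+G*J_z^>*\tau_z .
\]
The function $\tau_z$ is bounded, and $\|G*J_z^>\|_1\le\frac12$ for large $X$.
Iteration therefore gives $\|\tau_z\|_1\le2\|G*g\|_1\lesssim|\theta|^{-1}$. It follows that
\[
\|\tau_z-G*g^<\|_\infty\le\|G\|_1\bigl(\|g^>\|_\infty+\|J_z^>\|_\infty\|\tau_z\|_1\bigr)\lesssim|\theta|^{-2}R^{-d-3}.
\]
The integral of this bound over $I'$ is $O(\theta_0^{-1}R^{-d-3})=O(X^{-d-1+(2d+3)\alpha})$, which is negligible.
It remains to estimate
\begin{equation}\label{eq:integral}
\frac1{(2\pi)^{d+1}}\int_{I'}\int_{\T^d}e^{-i\theta t-ik\cdot x}H(\theta,k)\dd k\dd\theta,
\qquad H=\frac{\widehat{g^<}}{\hat F}.
\end{equation}

\smallskip\noindent
\emph{Step 2: High frequencies.}
Fix a smooth function $\chi:\R\times\R^d\to[0,1]$ that equals $1$ where $|\theta|+|k|^2\le1$ and vanishes where $|\theta|+|k|^2\ge4$.
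Let $\psi(\theta,k)=\chi(R^2\theta,Rk)$.
Let $\partial$ be the derivative in a coordinate $k_l$ for which $|x_l|\ge X/\sqrt d$.
By the truncation, evenness and \eqref{eq:decay},
\[
|\partial\hat F|\lesssim|k|,\qquad
|\partial^a\hat F|\lesssim R^{a-2}\quad(a\ge2),\qquad
|\partial^a\widehat{g^<}|+|\partial^a\psi|\lesssim R^a\quad(a\ge0).
\]
On the support of $1-\psi$ we have $\lambda\ge1/R$.
There, $|1/\hat F|\lesssim R^2$ and $|\partial^a\hat F/\hat F|\lesssim R^a$ for every $a\ge1$.
Thus $|\partial^m((1-\psi)H)|\lesssim R^{m+2}$ for each fixed $m$.
After $m$ integrations by parts on the torus, the contribution of $(1-\psi)H$ to \eqref{eq:integral} is $O(X^{2-\alpha m})$.
This is negligible if $m$ is chosen large.

\smallskip\noindent
\emph{Step 3: Low frequencies.}
Let
\[
H^*(\theta,k)=\frac A{\frac12\sigma^2|k|^2-i\theta}.
\]
On the support of $\psi$ we have $\lambda\le2/R$.
By \eqref{eq:taylor} and the $\ell^1$ bounds on $g^>$ and $J_z^>$, for $\theta\in I'$,
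\[
|H-H^*|\lesssim\frac{\lambda^2+R^{-3}}{\lambda^2}+\frac{\lambda^{2+2\zeta}+R^{-3}}{\lambda^4}\lesssim R^{-2-2\zeta}\lambda^{-4}.
\]
The integral of $\lambda^{-4}$ over $\{\lambda\le2/R\}$ is $O(R^{2-d})$.
Replacing $\psi H$ by $\psi H^*$ therefore costs $O(R^{-d-2\zeta})$.
This is negligible, because $(d+2\zeta)(1-\alpha)\ge d+\alpha$.

The integral of $\psi|H^*|$ over $|\theta|<\theta_0$ is $O(\theta_0R^{2-d})=O(X^{-d-2\alpha})$, which is also negligible.
Up to negligible terms, \eqref{eq:integral} thus equals
\begin{equation}\label{eq:smooth}
\frac1{(2\pi)^{d+1}}\int_{\R\times\R^d}e^{-i\theta t-ik\cdot x}\,\psi H^*\dd\theta\dd k
=A\int_{\R\times\R^d}h_{t-s}(x-y)\,\phi_R(s,y)\dd s\dd y .
\end{equation}
Here $\phi_R(s,y)=R^{-d-2}\phi(s/R^2,y/R)$, where $\phi$ is the inverse Fourier transform of $\chi$.
It is a Schwartz function with integral $1$.
The equality holds because the locally integrable function $H^*$ is the space-time Fourier transform of the tempered distribution $Ah$.

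\smallskip\noindent
\emph{Step 4: Removal of the smoothing.}
For $|y|\le X/2$, uniformly in $s\in\R$,
\[
|\nabla h_s(x-y)|\lesssim X^{-d-1},\qquad|\partial_sh_s(x-y)|\lesssim X^{-d-2}.
\]
The integral of $|h_{t-s}(x-y)-h_t(x)|\,|\phi_R(s,y)|$ over $|y|\le X/2$ is therefore
\[
O\bigl(RX^{-d-1}+R^2X^{-d-2}\bigr)=O(X^{-d-\alpha}).
\]
For $|y|>X/2$, we use $\int h_s(y)\dd y\le1$, the bound $h_t(x)\lesssim X^{-d}$, and the rapid decay of $\phi$.
They bound the same integral over this region by $O(R^{-d}(R/X)^m)$ for every fixed $m$, which is negligible for large $m$.
Hence \eqref{eq:smooth} differs from $Ah_t(x)$ by a negligible amount, and the proposition follows.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AN84} M.~Aizenman and C.~M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984).

\bibitem{AB89} F.~Avram and L.~Brown. A generalized H\"older inequality and a generalized Szeg\H{o} theorem. \emph{Proc. Amer. Math. Soc.} 107 (1989).

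\bibitem{BA91} D.~J.~Barsky and M.~Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19 (1991).

\bibitem{B26} A.~Blanc-Renaudie. Markovian renormalisation for percolation in high-dimension: semi-decidability of mean field behavior. arXiv:2609.20764 (2026).

\bibitem{BH26} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387 (2026).

\bibitem{CCHS25} S.~Chatterjee, P.~Chinmay, J.~Hanson and P.~Sosoe. Limiting distribution of the chemical distance in high dimensional critical percolation. Preprint (2025).

\bibitem{CHS23} S.~Chatterjee, J.~Hanson and P.~Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Commun. Math. Phys.} 403 (2023).

\bibitem{DL25} M.~Dickson and Y.~Liu. Decay of connection probability in high-dimensional continuum percolation. Preprint (2025).

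\bibitem{FH17} R.~Fitzner and R.~van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22 (2017).

\bibitem{Grim99} G.~Grimmett. \emph{Percolation}, 2nd edition. Springer (1999).

\bibitem{Hara08} T.~Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36 (2008).

\bibitem{HHS03} T.~Hara, R.~van der Hofstad and G.~Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31 (2003).

\bibitem{HS90} T.~Hara and G.~Slade. Mean-field critical behaviour for percolation in high dimensions. \emph{Commun. Math. Phys.} 128 (1990).

\bibitem{HH17} M.~Heydenreich and R.~van der Hofstad. \emph{Progress in High-Dimensional Percolation and Random Graphs}. Springer (2017).

\bibitem{HHHM} M.~Heydenreich, R.~van der Hofstad, T.~Hulshof and G.~Miermont. Backbone scaling limit of the high-dimensional IIC. Unpublished preprint.

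\bibitem{HH13} R.~van der Hofstad and M.~Holmes. The survival probability and $r$-point functions in high dimensions. \emph{Ann. of Math.} 178 (2013).

\bibitem{HS03} R.~van der Hofstad and G.~Slade. Convergence of critical oriented percolation to super-Brownian motion above $4+1$ dimensions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003).

\bibitem{Hol08} M.~Holmes. Convergence of lattice trees to super-Brownian motion above the critical dimension. \emph{Electron. J. Probab.} 13 (2008).

\bibitem{Jae79} F.~Jaeger. Flows and generalized coloring theorems in graphs. \emph{J. Combin. Theory Ser. B} 26 (1979).

\bibitem{KN09} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009).

\bibitem{Liu25} Y.~Liu. Gaussian deconvolution on $\R^d$ with application to self-repellent Brownian motion. Preprint.

\bibitem{LS24} Y.~Liu and G.~Slade. Gaussian deconvolution and the lace expansion. \emph{Probab. Theory Related Fields} (2024).

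\bibitem{LS26} Y.~Liu and G.~Slade. Crossover from subcritical to critical decay: random walk, self-avoiding walk, percolation. arXiv:2605.15545 (2026).

\bibitem{NW61} C.~St.~J.~A.~Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{J. London Math. Soc.} 36 (1961).

\bibitem{Sap10} A.~Sapozhnikov. Upper bound on the expected size of the intrinsic ball. \emph{Electron. Commun. Probab.} 15 (2010).

\bibitem{Tut61} W.~T.~Tutte. On the problem of decomposing a graph into $n$ connected factors. \emph{J. London Math. Soc.} 36 (1961).

\end{thebibliography}

\end{document}
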